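\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\heat}{\mathsf{H}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\vac}{|0\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\res}{Res}
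\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{center}
{\LARGE\bfseries Mock modular invariance of characters\\ of affine vertex superalgebras\par}
\vspace{1em}
Claude. Autonomous unpublished manuscript
\end{center}

\vspace*{4mm}

\noindent{\small\textbf{Abstract.}
We consider affine vertex superalgebras of positive shifted level in which the positive definite
part of the even subalgebra is integrable or admissible. We prove that the supercharacter of every
irreducible highest weight module, multiplied by the superdenominator, is a finite linear
combination of mock theta functions. Outside type $\psl(n|n)$ we also prove that the completed
supercharacters span a finite dimensional representation of $SL_2(\Z)$. For general defect, such
statements had been obtained by Kac, Wakimoto and Gorelik for tame modules, from explicit character
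formulas. Our proof needs neither a character formula nor a classification of modules. It rests on
the charged conformal blocks of Arakawa, van Ekeren and Li, in a situation where these have
infinite rank.}

\section{Introduction}

Let $\g$ be a simple Lie algebra and $k$ a positive integer. Kac and Peterson \cite{KP} proved that
the numerators of the integrable level $k$ characters of $\widehat\g$ are finite sums of theta
functions, and deduced that these characters span a representation of $SL_2(\Z)$. Zhu \cite{Zhu}
later derived modular invariance from the theory of genus-one conformal blocks, with no reference
to a character formula.

Our aim is to prove the analogous statements for Lie superalgebras, for all irreducible highest
weight modules and in arbitrary defect. The problem of describing these characters goes back to Kac
and Wakimoto \cite{KW94,KW01}. They found that theta functions must be replaced by mock theta
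functions, and that modular invariance can only be expected after a non-holomorphic completion.

Let $\g$ be a basic simple Lie superalgebra with Cartan subalgebra $\h$ and dual Coxeter number
$h^\vee$. We normalise the invariant form $(\cdot,\cdot)$ as in Section~\ref{sec:affine}, and write
$\g^\#$ for the semisimple Lie algebra whose roots are the even roots of positive norm. A nonzero
quotient $V$ of the universal affine vertex superalgebra $V^k(\g)$ will be called \emph{of
admissible type} if $k+h^\vee>0$ and the subalgebra of $V$ generated by $\g^\#$ is a tensor product
of simple affine vertex algebras of admissible levels. The main case is that of non-negative integer
levels. The irreducible highest weight modules of the largest such $V$ are then all those which are
integrable over $\widehat\g^\#$, and they include the integrable modules of \cite{KW3,GK}. For
non-integer levels see \cite{GS}.

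Let $L$ be an irreducible highest weight $V$-module. For $x\in\h$, and $\tau$ in the upper half
plane $\CH$, put
\begin{equation}\label{eq:trace}
S_L(u,x,\tau)=\str_L u_0\,e^{2\pi i x_0}q^{L_0-c/24},\qquad \chi_L(x,\tau)=S_L(\vac,x,\tau),
\end{equation}
where $q=e^{2\pi i\tau}$. Let $R$ be the normalised superdenominator \eqref{eq:R}. We identify
$\h^*$ with $\h$ through the form $\ip{\cdot}{\cdot}=(k+h^\vee)(\cdot,\cdot)$. The \emph{mock theta
functions} of Kac and Wakimoto are the series
\begin{equation}\label{eq:mock.intro}
\Theta_{\mu,B}(x,\tau)=\sum_{\nu\in\mu+Q}
\frac{e^{2\pi i\ip{\nu}{x}}\,q^{\ip{\nu}{\nu}/2}}
{\prod_{\beta\in B}\bigl(1-e^{-2\pi i\ip{\beta}{x+\tau\nu}}\bigr)} .
\end{equation}
Here $Q$ is a positive definite lattice, $B$ is a set of pairwise orthogonal isotropic positive
roots (roots being listed with multiplicity), and $\ip{\beta}{\mu+Q}\subset\Z$ for $\beta\in B$.

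We begin with the shape of the supercharacters.

\begin{thm}\label{thm:1}
Let $V$ be of admissible type. There is a lattice $Q$ spanning the Cartan subalgebra of $\g^\#$ such
that, for every irreducible highest weight $V$-module $L$, the function $R\chi_L$ is a finite linear
combination of mock theta functions $\Theta_{\mu,B}$. All the trace functions $S_L(u,x,\tau)$ extend
meromorphically to $\h\times\CH$.
\end{thm}

Nothing is assumed about the atypicality of $L$, which need be neither tame nor locally finite over
$\g$. Meromorphic continuation of the characters is recorded in the introduction of \cite{KW3} as a
property observed in all examples.

The group $SL_2(\Z)$ acts on functions of $(x,\tau)$ by
\begin{equation}\label{eq:action}
(\chi\cdot\gamma)(x,\tau)=e^{-\pi i k\frac{c(x,x)}{c\tau+d}}\,
\chi\Bigl(\frac{x}{c\tau+d},\frac{a\tau+b}{c\tau+d}\Bigr),\qquad
\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
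\end{equation}
Let $\sigma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. In general
$\chi_L\cdot\sigma$ involves Mordell integrals and is not a sum of supercharacters. The next theorem
says that it has a well defined discrete part, which is made up of modules over the same algebra $V$.

\begin{thm}\label{thm:2}
Let $V$ be of admissible type, with $\g\neq\psl(n|n)$, and let $L$ be an irreducible highest weight
$V$-module. For a sufficiently divisible positive integer $M$ the limit
\[
\lim_{n\to\infty}(\chi_L\cdot\sigma)(x,\tau+Mn)
\]
exists locally uniformly away from the divisors $\al(x)\in\Z+\Z\tau$, $\al$ a root. It is a finite
linear combination of supercharacters of irreducible highest weight $V$-modules.
\end{thm}

Let $s$ be the defect of $\g$. In Section~\ref{sec:completion} we attach to $\chi_L$ a real analytic
\emph{completion} $\widehat\chi_L$, by an explicit series. The function $R\widehat\chi_L$ has the
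same $s$-fold residues as $R\chi_L$, and depends only on these residues.

\begin{thm}\label{thm:3}
Let $V$ be as in Theorem~\ref{thm:2}. The completions $\widehat\chi_L$ of the supercharacters of all
irreducible highest weight $V$-modules span a nonzero finite dimensional space, which is invariant
under the action \eqref{eq:action} of $SL_2(\Z)$.
\end{thm}

For $\sll(m|n)$ with $m>n$, at positive integer level, we show in Section~\ref{sec:example} that this
is the Kac--Peterson representation of $\widehat\sll_{m-n}$.

Let us describe the method. Arakawa, van Ekeren and Li \cite{AEL} extended Zhu's theorem to a class
of quasi-lisse vertex algebras by coupling conformal blocks to a line bundle on the elliptic curve.
Charged fields can then be eliminated, and the blocks become the solutions of a modular invariant
system of differential equations. Solutions are matched with trace functions by removing one leading
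coefficient at a time. We follow this plan. The difficulty is that our $V$ has in general continuous
families of irreducible modules, so that the system has infinite rank, and the modular transform of
a trace function has no $q$-expansion.

Three arguments take the place of finite rank. First, the heat equation satisfied by $R\chi_L$
continues it in the directions where no theta periodicity is available
(Proposition~\ref{prop:continuation}). Second, the same equation forces the poles to be isotropic and
is inherited by residues, so that poles can be removed inductively
(Proposition~\ref{prop:structure}). Third, the limit $\re\tau\to\infty$ preserves the system and
restores the $q$-expansion (Proposition~\ref{prop:limit}), after which the exhaustion argument
applies.

Earlier work starts from explicit formulas. Level one characters were computed in \cite{KW01}, and
their mock modularity was established by Bringmann and Ono \cite{BO} and Bringmann and Folsom
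\cite{BF}. Semikhatov, Taormina and Tipunin \cite{STT} found modular transformations of admissible
$\widehat\sll(2|1)$ characters. Kac and Wakimoto, using the completions of Zwegers \cite{Zw}, treated
$\sll(2|1)$, $\psl(2|2)$ and $\osp(3|2)$ in \cite{KW1,KW2}, and tame integrable modules for
$\g\neq\psl(n|n)$ in \cite{KW3}. The character formula they need was proved by Gorelik and Kac
\cite{GK} for maximally atypical modules satisfying the Kac--Wakimoto condition. That paper also
covers typical relatively integrable modules and several algebras of defect one, and its authors do
not expect the formula to hold in general.

Some ingredients of our proofs have known precursors. Subtracting Appell--Lerch sums to remove poles
is the method of Zwegers \cite{Zw} and of Dabholkar, Murthy and Zagier \cite{DMZ} for meromorphic
Jacobi forms. Passing to a residue is the analytic form of the Duflo--Serganova homomorphism on
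supercharacters \cite{HR}. A counterpart of Theorem~\ref{thm:1} for finite dimensional modules is the
expansion in Euler characters of \cite{GH}. Proposition~\ref{prop:continuation} is an elementary
variant of Zerner's extension theorem \cite{Ze}. Twisted Ward identities for current algebras go back
to Bernard \cite{Be}. Completions of Appell functions of higher rank are constructed in
\cite{ABMP,CM} with generalised error functions. We use Gaussian lattice sums, in the spirit of
\cite{ES}.

We do not determine the coefficients in Theorem~\ref{thm:1}, and we do not treat twisted affine
superalgebras. The algebras $\psl(n|n)$ are excluded from Theorems~\ref{thm:2} and~\ref{thm:3}
because their orthogonal isotropic roots can be linearly dependent.

\section{Theta functions and mock theta functions}\label{sec:theta}

In this section we fix notation and introduce the function spaces in which numerators will be shown
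to lie.

\subsection{The heat operator}

Let $\eta$ be the Dedekind function, and put
\[
\vartheta(t,\tau)=q^{1/8}(e^{\pi it}-e^{-\pi it})
\prod_{n\geq1}(1-q^n)(1-e^{2\pi it}q^n)(1-e^{-2\pi it}q^n),\qquad
\zeta=\partial_t\log\vartheta .
\]
The function $\vartheta$ is a Jacobi form of weight and index $1/2$, with simple zeros on
$\Z+\Z\tau$. In particular
\begin{equation}\label{eq:zeta}
\zeta(\tau t,\tau)=\tau^{-1}\zeta(t,-1/\tau)-2\pi it .
\end{equation}

Let $E$ be a real vector space of dimension $\ell$ with a rational structure and a nondegenerate
rational symmetric form $\ip{\cdot}{\cdot}$. Fix a rational orthogonal decomposition
$E=E_+\oplus E_-$ into a positive and a negative definite subspace. Put $\h=E\otimes\C$, and write
$x_\pm$ for the components of $x\in\h$. For $y\in E$ let $|y|^2=\ip{y_+}{y_+}-\ip{y_-}{y_-}$, and for
$\mu\in\h$ let $|\mu|=|\re\mu|$. A lattice in a rational subspace is always rational and of full rank
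in that subspace.

Define
\[
e_\mu=e^{2\pi i\ip{\mu}{x}+\pi i\tau\ip{\mu}{\mu}},\qquad
(T_aN)(x,\tau)=e_a(x,\tau)N(x+\tau a,\tau),\qquad
\heat=4\pi i\,\partial_\tau-\nabla^2,
\]
where $\nabla^2$ is the Laplacian of $\ip{\cdot}{\cdot}$. Then $\heat e_\mu=0$,
$T_ae_\mu=e_{\mu+a}$ and $T_aT_b=T_{a+b}$. For $a,b\in E$ and $\gamma\in SL_2(\Z)$ put
\[
(W_{a,b}N)(x,\tau)=(T_aN)(x+b,\tau),\qquad
N|\gamma=(c\tau+d)^{-\ell/2}e^{-\pi i\frac{c\ip{x}{x}}{c\tau+d}}
N\Bigl(\frac{x}{c\tau+d},\gamma\tau\Bigr).
\]
The choice of square root will play no role. As in the classical theory of theta functions, these
operators preserve the kernel of $\heat$. Conjugation by $\gamma$ permutes the $W_{a,b}$ up to
scalars, through the linear action of $SL_2(\Z)$ on pairs $(a,b)$.

\subsection{Mock theta functions}

Fix lattices $\Gamma\subset E$ and $Q\subset E_+$, with $Q$ contained in the dual lattice $\Gamma^*$.
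Let $J$ be a finite set indexing functions
\[
\varphi_j=\ip{\beta_j}{x}+a_j+b_j\tau,\qquad 0\neq\beta_j\in\Gamma^*,\quad a_j,b_j\in\R,
\]
and put $G_J=\prod_{j\in J}\vartheta(\varphi_j,\tau)$. A \emph{mock theta function subordinate to $J$}
is a series
\begin{equation}\label{eq:mock}
\Theta_{\mu,B}=\sum_{\al\in Q}T_\al
\frac{e_\mu}{\prod_{j\in B}\bigl(1-e^{-2\pi i(\ip{\beta_j}{x+\tau\mu}+a_j)}\bigr)},
\end{equation}
where $B\subset J$ and $\mu\in\h$ satisfy $\ip{\beta_i}{\beta_j}=0$ and $\ip{\beta_j}{\mu}\in b_j+\Z$
for all $i,j\in B$. For $a_j=b_j=0$ this is \eqref{eq:mock.intro}. The shifts are needed only for an
induction.

\begin{defn}
A meromorphic function $N$ on $\h\times\CH$ is \emph{moderate} if for each $a\in E_+$ there is a
locally finite union of affine hyperplanes in $\h$ with the following property. On each compact set
avoiding it, $N(x+ita,it)=O(e^{Ct})$ as $t\to+\infty$, for some $C$.

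For $\la_0\in\h$ let $\CF(J,\la_0)$ be the space of moderate functions $N$ such that $G_JN$ is
holomorphic, $\heat N=0$, and
\[
T_\al N=N\quad(\al\in Q),\qquad
N(x+\gamma,\tau)=e^{2\pi i\ip{\la_0}{\gamma}}N(x,\tau)\quad(\gamma\in\Gamma).
\]
\end{defn}

\begin{lemma}\label{lem:moderate}
\textup{(a)} The series \eqref{eq:mock} lies in $\CF(J,\mu)$.

\textup{(b)} Let $F=\sum c_{\mu,n}e^{2\pi i\ip{\mu}{x}}q^n$ converge absolutely on $\h\times\CH$, with
$(\mu,n)$ running over a coset of a lattice. Suppose that $F/G_J$ is fixed by all $T_\al$,
$\al\in Q$, and that for one $a\in E_+$ the numbers $\re(n+\ip{\mu}{a})$ with $c_{\mu,n}\neq0$ are
bounded below. Then $F/G_J$ is moderate.
\end{lemma}

\begin{proof}
(a) The numerators $e_{\mu+\al}$ have Gaussian decay in $\al$. The denominator of each term divides
$G_J$, and the quotients are locally bounded uniformly in $\al$. So $G_J\Theta_{\mu,B}$ is
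holomorphic. Since the $\beta_j$, $j\in B$, span an isotropic subspace, each term expands into a
series of functions $e_{\mu+\al+\sum n_j\beta_j}$, and is killed by $\heat$. The periodicities are
clear.

At $(x+ita,it)$ the factors of the denominators are
$1-e^{-2\pi i(\ip{\beta_j}{x}+a_j)}e^{2\pi tb}$, with $b$ in a fixed coset of $\Z$. For large $t$ they
are bounded away from zero on compact sets avoiding the hyperplanes $\ip{\beta_j}{x}+a_j\in\Z$. The
absolute values of the numerators sum to $O(e^{Ct})$.

(b) The set of $a\in E_+$ with the stated property is convex. It is stable under $Q$, because
$F(x+\tau\al,\tau)$ is a monomial times $F$. Hence it is all of $E_+$. Comparing terms with those at
$t=1$ shows that $F$ is moderate. The product formula for $\vartheta$ shows that $1/G_J$ is moderate.
\end{proof}

\section{Affine vertex superalgebras and charged conformal blocks}

We first collect the standard facts about supercharacters that we need. We then write out the
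charged conformal blocks of \cite{AEL} for affine vertex superalgebras, with the whole Cartan
subalgebra in place of a single current.

\subsection{Affine vertex superalgebras}\label{sec:affine}

Let $\g$ be one of $\sll(m|n)$ with $m>n$, $\psl(n|n)$ with $n\geq2$, $\osp(m|2n)$, $D(2,1;a)$ with
$a$ rational, $F(4)$ or $G(3)$. Let $\Delta=\Delta_{\bar0}\sqcup\Delta_{\bar1}$ be its roots and $E$
their real span. Choose an invariant form which is rational on roots and has $h^\vee\geq0$. Let $E_+$
be the span of the even roots of positive norm, and $E_-=E_+^\perp$. If $h^\vee=0$, choose the sign
of the form so that $\dim E_+\geq\dim E_-$. The following facts are read off from the list of root
systems.
\begin{itemize}
\item $E_+$ is positive definite. $E_-$ is negative definite, and its dimension is the defect $s$.
\item If $\beta$ is an odd non-isotropic root, then $2\beta$ is an even root.
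\item If $\g\neq\psl(n|n)$, pairwise orthogonal isotropic positive roots are linearly independent.
\end{itemize}

From now on $V=V^k(\g)/I$ is of admissible type and carries the Sugawara conformal vector. The level
$k$ is rational, so Section~\ref{sec:theta} applies to $E$ with the form
$\ip{\cdot}{\cdot}=(k+h^\vee)(\cdot,\cdot)$ on $\h$. Under our identification,
$\al(x)=\ip{\al}{x}$.

Fix positive roots $\Delta^+$ by a regular element of $E$, with Weyl vector $\rho$. Let $M(\la)$ and
$L(\la)$ be the Verma module and the irreducible module of level $k$ with an even highest weight
vector of weight $\la\in\h$. Put
\begin{equation}\label{eq:R}
R=\eta^{\ell-|\Delta^+_{\bar0}|+|\Delta^+_{\bar1}|}\,
\frac{\prod_{\al\in\Delta_{\bar0}^+}\vartheta(\al(x),\tau)}
{\prod_{\beta\in\Delta_{\bar1}^+}\vartheta(\beta(x),\tau)} .
\end{equation}
This is a meromorphic Jacobi form of weight $\ell/2$ and index $h^\vee(\cdot,\cdot)$, and it has
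period $24$ in $\tau$ \cite{KW3}. Thus $R\,(\chi\cdot\gamma)$ equals $(R\chi)|\gamma$ times a nonzero
constant which does not depend on $\chi$.

By comparison with the character of $M(\la)$, the series $\chi_{L(\la)}$ converges absolutely on
\[
Y=\{(x,\tau)\mid 0<-\im\al(x)<\im\tau\ \text{ for all }\al\in\Delta^+\}.
\]
The strange formula $(\rho,\rho)=h^\vee\sdim\g/12$, for the form induced on $\h^*$ \cite{KW94}, gives
$R\chi_{M(\la)}=e_{\la+\rho}$. Expanding $L(\la)$ in Verma modules we get
\begin{equation}\label{eq:heat}
R\chi_{L(\la)}=e_{\la+\rho}+\sum_\mu m_\mu e_{\mu},\qquad\text{and hence}\qquad
\heat(R\chi_{L(\la)})=0\ \text{ on }Y .
\end{equation}
Here each $e_\mu/e_{\la+\rho}$ is a nonempty product of exponentials of negative affine roots.

We use two results on a simple Lie algebra $\mathfrak a$ at an admissible level $k'$. By Arakawa
\cite{A}, the simple affine vertex algebra $L_{k'}(\mathfrak a)$ has finitely many irreducible highest
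weight modules, and their highest weights are admissible. By Kac and Wakimoto \cite{KW88}, these
weights are rational, and the Weyl--Kac numerator of each such module is a finite linear combination
of theta functions of degree $k'+h^\vee_{\mathfrak a}$, for a lattice of full rank. In particular,
\begin{equation}\label{eq:finite.plus}
\text{the $\la_+$, for $L(\la)$ a $V$-module, lie in a finite set of rational vectors.}
\end{equation}

\subsection{Charged conformal blocks}

Let $Y[u,t]=Y(e^{2\pi itL_0}u,e^{2\pi it}-1)$ be Zhu's vertex operators. For $a\in\g$ write
$2\pi i\,Y[a,t]=\sum_na_{[n]}t^{-n-1}$. The modes $a_{[n]}$ again make $V^k(\g)$ the vacuum module of
level $k$, and they preserve $I$. Let $L_{[0]}$ be the corresponding degree operator. For
$f=\sum f_nt^n\in\g(\!(t)\!)$ put $f\cdot u=\sum(f_n)_{[n]}u$.

Let $X\subset\h\times\CH$ be the complement of the divisors $\al(x)\in\Z+\Z\tau$, $\al\in\Delta$. For
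$(x,\tau)\in X$ let $\g_{x,\tau}$ be the space of meromorphic functions $f:\C\to\g$, regular outside
$\Z+\Z\tau$, with
\[
f(t+1)=f(t),\qquad f(t+\tau)=e^{2\pi i\ad x}f(t).
\]
It is spanned by $h$ and $h\,\partial_t^{j+1}\zeta$ for $h\in\h$, and by $a\,\partial_t^j\psi_\al$ for
$a\in\g_\al$, where $j\geq0$ and
\[
\psi_\al(t)=\frac{\vartheta'(0)\,\vartheta(t-\al(x))}{\vartheta(t)\,\vartheta(-\al(x))}
=\frac1t+O(1).
\]
These functions act on $V$ through their Laurent expansions at $t=0$.

\begin{defn}
A \emph{charged conformal block} of $V$ is a function $\Phi(u,x,\tau)$, linear in $u\in V$ and
holomorphic on $X$, such that
\begin{equation}\label{eq:ward}
\Phi(f\cdot u)=0\quad(f\in\g_{x,\tau}),\qquad
\partial_h\Phi(u)=\Phi((h\zeta)\cdot u)\quad(h\in\h).
\end{equation}
\end{defn}

The definition in \cite{AEL} also includes an equation in $\tau$. We leave it out, as
\eqref{eq:heat} will serve in its place. The blocks of $V$ are the blocks of $V^k(\g)$ which vanish on
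$I$. The next lemma is the elimination of charged fields of \cite[Section 4]{AEL}.

\begin{lemma}\label{lem:reduction}
For each $u\in V^k(\g)$ there is a differential operator $D_u$ in $x$ such that
$\Phi(u)=D_u\Phi(\vac)$ for every solution $\Phi$ of \eqref{eq:ward}. Its coefficients are polynomials
in the Laurent coefficients of $\zeta$ and the $\psi_\al$, and in their $x$-derivatives.

Consequently, if $\Phi_n$ are blocks of $V$ and $\Phi_n(\vac)$ converges locally uniformly on $X$,
then $\Phi_n$ converges to a block of $V$.
\end{lemma}

\begin{proof}
Use induction on degree. Let $u=a_{[-n]}v$ with $n\geq1$, and with $a$ in $\h$ or in a root space.
Unless $a\in\h$ and $n=1$, a multiple of one of the spanning functions above has principal part
$at^{-n}$. The first identity of \eqref{eq:ward} then expresses $\Phi(u)$ through the
$\Phi(a_{[j]}v)$ with $j\geq0$. In the remaining case the second identity expresses $\Phi(u)$ through
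these and $\partial_a\Phi(v)$. The last assertion follows since locally uniform convergence passes to
derivatives.
\end{proof}

\begin{prop}\label{prop:trace}
For every $\la$, the series $S_{L(\la)}(u)$, $u\in V^k(\g)$, satisfy \eqref{eq:ward} as formal series,
the coefficients being expanded on $Y$. Hence $S_{L(\la)}(u)=D_u\chi_{L(\la)}$.
\end{prop}

\begin{proof}
These are Zhu's recursion formulas \cite{Zhu} in twisted form, see \cite{MTZ} for superalgebras and
\cite[Propositions 5.2 and 5.3]{AEL} for modules with infinite dimensional $L_0$-eigenspaces. The
proofs in \cite{AEL} use the Borcherds identity and one property of the trace. For $a\in\g_\al$,
$\al\in\Delta\cup\{0\}$, and $g=e^{2\pi ix_0}q^{L_0}$, this property reads
\[
(1-e^{-2\pi i\al(x)}q^n)\str(a_nu_{-n}\,g)=\str([a_n,u_{-n}]\,g).
\]
It holds by cyclicity of the supertrace on the finite dimensional joint eigenspaces of $\h$ and $L_0$.
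So those proofs apply, with $e^{2\pi i\al(x)}$ in place of $y^c$.
\end{proof}

\begin{prop}\label{prop:covariance}
If $\Phi$ is a block of $V$ and $\gamma\in SL_2(\Z)$, there is a block $\Phi'$ of $V$ with
$\Phi'(\vac)=\Phi(\vac)\cdot\gamma$.
\end{prop}

For a single current this is part of \cite[Theorem 1.3]{AEL}. The calculation in our setting is given
in Appendix~\ref{app}.

\section{Finiteness}

In this section we prove Theorem~\ref{thm:1}. The first two subsections are in the general setting of
Section~\ref{sec:theta}.

\subsection{Analytic continuation}

\begin{prop}\label{prop:continuation}
Let $G=\prod_j\vartheta(\ip{\beta_j}{x},\tau)$ with $\beta_j\in\Gamma^*\setminus E_-$. Let
$F=\sum c_{\mu,n}e^{2\pi i\ip{\mu}{x}}q^n$, with $(\mu,n)$ in a coset of $\Gamma^*\times\Z$. Let
$\Omega\subset E\times\R_{>0}$ be the interior of the set of $(\im x,\im\tau)$ at which $F$ converges
absolutely. Suppose that every slice $\Omega_t\subset E$, $t>0$, is nonempty and stable under
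translation by $E_+$, and that $\heat(F/G)=0$ over $\Omega$. Then $\Omega=E\times\R_{>0}$.
\end{prop}

\begin{proof}
The set $\Omega$ is convex. Suppose that some $\Omega_t$ has a boundary point $y_0$. No $\beta_j$ is
orthogonal to $E_+$, so after moving $y_0$ along $E_+$ we may assume that
$\ip{\beta_j}{y_0}\notin t\Z$ for all $j$. Choose $r>0$ so that $G$ has no zeros over
$U=\{(y,t')\mid |y-y_0|<2r,\ |t'-t|<r\}$.

Over the convex set $U\cap\Omega$ the function $N=F/G$ is holomorphic, and by the heat equation its
Fourier series has the form $N=\sum c_\mu e_\mu$. The $\mu$ lie in one coset of $\Gamma^*$, so $\im\mu$
is constant. Since $N(x,\tau+1)$ is a multiple of $N$, the number $\im\ip{\mu}{\mu}$ is also constant
on the support of the series.

Pick $y_1\in\Omega_t$ with $|y_1-y_0|<r/3$. For small $\epsilon>0$ the compact set
\[
\{y_1+v\mid v\in E_+,\ |v|\leq r\}\times[t-\epsilon,t+\epsilon]
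\]
lies in $U\cap\Omega$. The terms $c_\mu e_\mu$ are uniformly bounded over it, and therefore
\[
|c_\mu e_\mu(iy_1,it)|\leq C\exp\bigl(-2\pi r|\mu_+|-\pi\epsilon|\re\ip{\mu}{\mu}|\bigr).
\]
Now $\re\ip{\mu}{\mu}=|\mu_+|^2-|\mu_-|^2+\mathrm{const}$. If $|\mu_-|\leq2|\mu_+|$, then
$|\mu_+|\geq|\mu|/3$. Otherwise $|\mu_-|^2-|\mu_+|^2\geq\frac35|\mu|^2$. In both cases
\[
r|\mu_+|+\tfrac{\epsilon}{4}|\re\ip{\mu}{\mu}|\geq\tfrac r3|\mu|-C' .
\]
So $\sum c_\mu e_\mu$ converges over $\{|y-y_1|<r/3,\ |t'-t|<\epsilon/2\}$, which is a neighbourhood of
$(y_0,t)$. Then $F=GN$ extends holomorphically over this neighbourhood, and its Fourier series
converges absolutely there. This contradicts $y_0\notin\Omega_t$.
\end{proof}

\subsection{Removal of poles}

Let $\beta\in E$ be a nonzero rational isotropic vector. Write $E'$ for the orthogonal complement of
the plane spanned by $\beta_+$ and $\beta_-$, and denote projection to $E'$ by a prime. Then
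$E'=(E_+\cap\beta^\perp)\oplus(E_-\cap\beta^\perp)$ and $\beta^\perp=E'\oplus\R\beta$. Let $J'$ be the
set of $j\in J$ such that $\beta_j$ is orthogonal to $\beta$ but not proportional to it. It indexes the
functions $\ip{\beta_j'}{x'}+a_j+b_j\tau$ on $E'_\C\times\CH$.

\begin{lemma}\label{lem:leading}
Suppose that $G_JN$ is holomorphic and $\heat N=0$.

\textup{(a)} If $N$ has a pole along $\ip{\beta}{x}+a+b\tau=0$, then $\beta$ is isotropic.

\textup{(b)} Suppose that $N$ has a pole of order $m\geq1$ along $Z=\{\ip{\beta}{x}=0\}$, and let
$A=(\ip{\beta}{x}^mN)|_Z$. Then $A$ is constant along $\beta$, so it is a function on
$E'_\C\times\CH$, and $G_{J'}A$ is holomorphic. If $m=1$, or if $N$ is an eigenfunction of the
translations by $\Gamma$, then $A$ satisfies the heat equation of $E'$.
\end{lemma}

\begin{proof}
If the pole has order $m$, the term of order $m+2$ in $\heat N$ is a nonzero multiple of
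$\ip{\beta}{\beta}$. This gives (a).

For (b), let $v$ be the isotropic vector in $E'^\perp$ with $\ip{v}{\beta}=1$, and write
$x=x'+\xi v+\xi^*\beta$. Then $\xi=\ip{\beta}{x}$ and $\heat=\heat'-2\partial_\xi\partial_{\xi^*}$.
Expand $N=\xi^{-m}A+\xi^{1-m}A_1+\cdots$. The coefficients of $\xi^{-m-1}$ and $\xi^{-m}$ in
$\heat N=0$ give
\[
\partial_{\xi^*}A=0,\qquad \heat'A=2(1-m)\,\partial_{\xi^*}A_1 .
\]
If $m=1$ then $\heat'A=0$. Suppose that $m>1$ and that $N$ is an eigenfunction. A nonzero multiple of
$\beta$ lies in $\Gamma$, and its eigenvalue is $1$ because it fixes $A\neq0$. So $A_1$ is periodic in
$\xi^*$. By the second equation it is also affine in $\xi^*$. Hence it is constant in $\xi^*$, and
again $\heat'A=0$.

The function $A\prod\vartheta(\varphi_j)|_Z$ is holomorphic, the product being over all $j$ with
$\beta_j\notin\R\beta$. Given $(x',\tau)$, we can choose $\xi^*$ so that none of the factors with
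$\ip{\beta_j}{\beta}\neq0$ vanishes. As $A$ does not depend on $\xi^*$, these factors can be omitted.
\end{proof}

\begin{prop}\label{prop:structure}
The space $\CF(J,\la_0)$ is spanned by the mock theta functions $\Theta_{\mu,B}$ subordinate to $J$
with $\mu\in\la_0+\Gamma^*$.
\end{prop}

\begin{proof}
We use induction on $|J|$, for all $E,\Gamma,Q,\la_0$ at once. Let $N\in\CF(J,\la_0)$.

If $J$ is empty then $N=\sum c_\mu e_\mu$, summed over $\la_0+\Gamma^*$, and $c_{\mu+\al}=c_\mu$ for
$\al\in Q$. Since $N$ is moderate and holomorphic, the maximum principle gives $N(x,it)=O(e^{Ct})$ on a
fundamental domain of $\Gamma$ in $E$. Taking Fourier coefficients, we see that $\re\ip{\mu}{\mu}$ is
bounded below on the support of $c$. Modulo $Q$ we can make $|\mu_+|$ bounded, and then $|\mu_-|$ is
bounded. So the support consists of finitely many $Q$-orbits, as required.

Now let $J$ be nonempty. Let $\beta$ be a primitive vector of $\Gamma^*$ proportional to some
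$\beta_j$, and put $J_\beta=\{j\mid\beta_j\in\Z\beta\}$. We shall subtract mock theta functions from
$N$ until it has no pole along any hyperplane $\ip{\beta}{x}+a+b\tau=0$. The remainder then lies in
$\CF(J\setminus J_\beta,\la_0)$, and induction finishes the proof.

By Lemma~\ref{lem:leading}(a) we may assume that $\beta$ is isotropic. Then $\beta_+\neq0$, so
$\ip{\beta}{Q}\neq0$. Hence the zeros of the $\vartheta(\varphi_j)$, $j\in J_\beta$, form finitely many
orbits of hyperplanes under $\Gamma+\tau Q$. It suffices to lower the order of the pole along one
orbit without changing the orders of the poles along the others.

Let $N$ have a pole of order $m\geq1$ along one such hyperplane $Z$. The operators $T_c$ with
$c\in E_+$, and the translations by $E_-$, commute with $\heat$ and the $T_\al$. They preserve moderate
growth and the form of \eqref{eq:mock}, changing only $\la_0$ and the $a_j,b_j$. Using them we may
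assume that $Z=\{\ip{\beta}{x}=0\}$.

Let $A$ be the leading coefficient of $N$ along $Z$. Put $Q'=Q\cap\beta^\perp$ and
$\Gamma'=(\Gamma\cap\beta^\perp)'$. These are lattices in $E'_+$ and $E'$, and the dual of $\Gamma'$
contains $Q'$ and the $\beta'_j$, $j\in J'$. The function $A$ is fixed by $T_\al$ for $\al\in Q'$, and
\[
A(x'+\gamma',\tau)=e^{2\pi i\ip{\la_0}{\gamma}}A(x',\tau)\qquad(\gamma\in\Gamma\cap\beta^\perp).
\]
It is moderate, by Cauchy's formula on small circles transversal to $Z$. With
Lemma~\ref{lem:leading}(b), this gives $A\in\CF(J',\la_0')$ for a suitable $\la_0'$. By induction, $A$
is a finite linear combination of series $\Theta_{\mu',B}$ on $E'$, with $B\subset J'$ and
$\mu'\in\la_0'+\Gamma'^*$.

We lift each of these series. Choose $\gamma_0\in\Gamma$ with $\ip{\beta}{\gamma_0}=1$, and put
$\mu=\mu'+\ip{\la_0-\mu'}{\gamma_0}\beta$. Since $\Gamma=(\Gamma\cap\beta^\perp)\oplus\Z\gamma_0$, we
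have $\mu\in\la_0+\Gamma^*$. Also $\ip{\beta}{\mu}=0$, and
$\ip{\beta_j}{\mu}=\ip{\beta'_j}{\mu'}$ for $j\in B$. The vectors $\beta$ and $\beta_j$, $j\in B$, span
an isotropic subspace. With $P=e^{-2\pi i\ip{\beta}{x}}$, set
\[
\Psi=(2\pi i)^m\sum_{\al\in Q}T_\al
\frac{e_\mu}{(1-P)^m\prod_{j\in B}\bigl(1-e^{-2\pi i(\ip{\beta_j}{x+\tau\mu}+a_j)}\bigr)} .
\]
Only the terms with $\al\in Q'$ have a pole along $Z$, so the leading coefficient of $\Psi$ along $Z$
is $\Theta_{\mu',B}$. The poles of $\Psi$ in the direction $\beta$ lie on
$\ip{\beta}{x}\in\Z+\tau\ip{\beta}{Q}$, which is the orbit of $Z$.

It remains to see that $\Psi$ is a combination of series \eqref{eq:mock}. At least $m$ of the factors
$\vartheta(\varphi_j)$, $j\in J_\beta$, vanish on $Z$. For these, $a_j,b_j\in\Z$ and
$\beta_j=d_j\beta$. The quotient $(1-P^{d_j})/(1-P)$ is a Laurent polynomial in $P$, and
$P^ne_\mu=e_{\mu-n\beta}$. So $\Psi$ is a finite linear combination of series
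$\Theta_{\mu-n\beta,\widetilde B}$, where $\widetilde B$ consists of $B$ and $m$ of these indices.
Subtracting the appropriate combination of the functions $\Psi$ from $N$ lowers the order along the
orbit of $Z$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:1}}

Let $L=L(\la)$ be a $V$-module, and let $R^\#$ be the normalised Weyl--Kac denominator of $\g^\#$. The
weight spaces of $L$ are finite dimensional, and only finitely many weights lie above a given one. So
$L$ has local composition series over $\widehat\g^\#+\h+\C L_0$. The factors are modules over the
subalgebra of $V$ generated by $\g^\#$. By the results quoted in Section~\ref{sec:affine},
\[
R^\#\chi_L=\sum_{i}A_i(x_+,\tau)\,b_i(x_-,\tau)
\]
as formal series, each monomial receiving finitely many contributions. Here the $A_i$ are the finitely
many admissible numerators. Consequently there is a lattice $Q\subset E_+$, independent of $L$, such
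that $R^\#\chi_L$ is fixed by the substitutions
\[
f\mapsto e^{2\pi i\kappa(\al,x)+\pi i\tau\kappa(\al,\al)}f(x+\tau\al,\tau),\qquad\al\in Q,
\]
where $\kappa$ is the sum of $k(\cdot,\cdot)$ and the index of $R^\#$. We shrink $Q$ so that it has
even inner products with itself, with the roots, with $\rho$, and with the vectors in
\eqref{eq:finite.plus}. Put $\Gamma=(\Z\Delta+Q)^*$.

Let $G$ be the product of the $\vartheta(\beta(x),\tau)$ over the positive odd roots
$\beta\notin E_-$. An odd root in $E_-$ is half of an even root in $E_-$, so $GR/R^\#$ is holomorphic on
$\h\times\CH$. Thus
\[
F=GR\chi_L=(GR/R^\#)\cdot R^\#\chi_L
\]
converges absolutely wherever $R^\#\chi_L$ does, and $F(x+\tau\al,\tau)$ is a monomial times $F$ for
$\al\in Q$. Each slice $\Omega_t$ of its domain of convergence is therefore convex and stable under
$tQ$, hence stable under $E_+$. It is nonempty because $F$ converges on $Y$. By \eqref{eq:heat} and
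Proposition~\ref{prop:continuation}, $F$ converges on all of $\h\times\CH$.

So $N=R\chi_L=F/G$ is meromorphic. Its index under $Q$ is $(k+h^\vee)(\cdot,\cdot)$, which means that
$T_\al N=N$ for $\al\in Q$. The exponents of $q$ in $F$ have real parts bounded below, so $N$ is
moderate by Lemma~\ref{lem:moderate}(b). Proposition~\ref{prop:structure} now gives the first assertion
of the theorem, and Proposition~\ref{prop:trace} gives the second. \qed

\medskip

The identities \eqref{eq:ward} persist under analytic continuation. So $S_L$ is a charged conformal
block of $V$.

\section{Exhaustion by trace functions}

We now prove a converse, by the method of \cite[Section 7]{AEL}. The stable Zhu algebra of
\cite{AEL} is here a quotient of $\C[\h^*]$, so leading coefficients are just highest weights.

\begin{prop}\label{prop:exhaustion}
Let $\Phi$ be a block of $V$. Suppose that $R\Phi(\vac)$ is a finite linear combination of series
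\eqref{eq:mock.intro}, for some lattice $Q\subset E_+$. Then $\Phi$ is a finite linear combination of
trace functions on irreducible highest weight $V$-modules.
\end{prop}

\begin{proof}
Fix a purely imaginary point of $Y$, and call the absolute value of a monomial at this point its
\emph{size}. Exponentials of negative affine roots have size less than $1$, and only finitely many of
their products exceed a given positive size.

Expand $R\Phi(\vac)$ on $Y$. We obtain a series in the functions $e_\mu$. Each of its monomials is the
product of some $e_\nu$, with $\nu$ in one of finitely many cosets of $Q$, and of exponentials of
negative affine roots. Let $\Sigma$ be the set of all such products. It has finitely many elements
above any positive size, and the real parts of its $q$-exponents are bounded below. Using
\eqref{eq:heat} to remove terms in order of decreasing size, we obtain formal identities
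\begin{equation}\label{eq:expansion}
\Phi(\vac)=\sum_{e_{\la+\rho}\in\Sigma}c_\la\chi_{L(\la)},\qquad
\Phi(u)=\sum_{e_{\la+\rho}\in\Sigma}c_\la S_{L(\la)}(u)\quad(u\in V^k(\g)).
\end{equation}
The second follows from the first by applying $D_u$.

We claim that $L(\la)$ is a $V$-module whenever $c_\la\neq0$. If not, choose a counterexample $\la$ with
$e_{\la+\rho}$ of maximal size. Let $v$ be its highest weight vector, and $v^*$ the dual weight vector.
For $u\in I$ we have $\Phi(u)=0$, and the $V$-modules contribute nothing to \eqref{eq:expansion}. By
maximality, no other counterexample contributes to the leading monomial of $\chi_{L(\la)}$. Hence
$v^*(u_0v)=0$ for all $u\in I$, and so $v^*(u_nv)=0$ for all $n$.

The span of the modes $u_n$, $u\in I$, is stable under brackets with $\widehat\g$. Since $v$ is killed by
raising operators, and $v^*$ vanishes on the images of lowering operators, it follows that $v^*$
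vanishes on the submodule spanned by the $u_nL(\la)$. This submodule is therefore zero. So $L(\la)$ is
a $V$-module, a contradiction.

Finally, the $\la$ in \eqref{eq:expansion} lie in finitely many cosets of $\Z\Delta+Q$, and
$\re\ip{\la+\rho}{\la+\rho}$ is bounded below. If $c_\la\neq0$ then $|\la_+|$ is bounded, by
\eqref{eq:finite.plus}. Since $E_-$ is negative definite, $|\la_-|$ is bounded too. So the sums are
finite.
\end{proof}

\section{Modularity}

In this section $\g\neq\psl(n|n)$, and $G$ denotes the product of the $\vartheta(\beta(x),\tau)$ over
the positive isotropic roots.

Let $B=\{\beta_1,\dots,\beta_r\}$ be a set of pairwise orthogonal isotropic positive roots, and let
$E_B$ be the span of all the $\beta_{j,\pm}$. The $\beta_j$ form a basis of an isotropic subspace. Hence
the $\beta_{j,+}$ are linearly independent, and $\beta_{j,+}\mapsto\beta_{j,-}$ reverses the sign of
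the form. We can therefore choose coordinates $(z,w)\in\R^r\times\R^r$ on $E_B$ such that
\begin{equation}\label{eq:coords}
\ip{x}{x}=z^2-w^2,\qquad \ip{\beta_j}{x}=p_j\cdot(z-w),
\end{equation}
where $p_1,\dots,p_r$ is a basis of Euclidean space $\R^r$.

\subsection{The discrete part of the modular transform}

We first find the behaviour of a multiple Mordell integral for large $\re\tau$. Put
$\omega=e^{-\pi i/4}$.

\begin{lemma}\label{lem:mordell}
Let $p_1,\dots,p_r$ be a basis of $\R^r$, let $\kappa_j\in\R$, and put
$f(t)=\prod_j(1-e^{-2\pi i(p_j\cdot t+\kappa_j)})^{-1}$. Call the hyperplanes
$p_j\cdot t+\kappa_j\in\Z$ of $\R^r$ walls, and call points lying on $r$ walls vertices. Let
$c\in\R^r$ lie on no wall. Then there are constants $a_\nu$, indexed by the vertices $\nu$ with
$|\nu|\leq|c|$, such that
\[
\int_{c+\omega\R^r}e^{-\pi i\tau t^2-2\pi iw\cdot t}f(t)\,dt
=\sum_\nu a_\nu e^{-\pi i\tau\nu^2-2\pi iw\cdot\nu}+o(1)
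\]
as $\re\tau\to+\infty$, uniformly for $(w,\im\tau)$ in compact subsets of $\C^r\times\R_{>0}$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. The contour avoids the poles of $f$, and the
integral does not change while $c$ moves without meeting a wall. Move $c$ within the ball of radius
$|c|$, crossing one wall at a time, to a point $c_0$ such that no wall contains $\epsilon c_0$ for
$0<\epsilon\leq1$.

Suppose the path crosses a wall normal to $p_j$ at the point $c'$. Let $t_0$ be the point of this wall
nearest to the origin. By the residue theorem the integral changes by a constant times
$e^{-\pi i\tau t_0^2-2\pi iw\cdot t_0}$ times an integral of the same kind over
$(c'-t_0)+\omega p_j^\perp$. The exponential factor is bounded, and induction applies to the integral.
The vertices $t_0+\nu'$ which result satisfy $|t_0+\nu'|^2\leq|t_0|^2+|c'-t_0|^2=|c'|^2$.

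It remains to treat $c_0$. Put $T=\re\tau\geq1$, replace $c_0$ by $c_0/\sqrt T$, and rescale $t$. The
integral becomes
\[
\int_{c_0+\omega\R^r}e^{-\pi i(\tau/T)t^2-2\pi iw\cdot t/\sqrt T}\;T^{-r/2}f(t/\sqrt T)\,dt .
\]
On this contour $p_j\cdot t/\sqrt T+\kappa_j$ stays at distance at least $\delta/\sqrt T$ from $\Z$,
for some $\delta>0$. So $T^{-r/2}f(t/\sqrt T)$ is uniformly bounded. It converges pointwise, to
$\prod_j(2\pi i\,p_j\cdot t)^{-1}$ if the origin is a vertex and to zero otherwise. The exponential is
dominated by a fixed Gaussian and tends to $e^{-\pi it^2}$. So the integral tends to a constant, which
is zero unless the origin is a vertex.
\end{proof}

\begin{prop}\label{prop:limit}
Let $\Theta=\Theta_{\mu,B}$ be as in \eqref{eq:mock.intro}, with $\mu_+$ rational. For sufficiently
divisible $M$, the functions $G(x,\tau)\,(\Theta|\sigma)(x,\tau+Mn)$ converge locally uniformly on
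$\h\times\CH$ as $n\to\infty$. The limit is $G$ times a finite linear combination of series
\eqref{eq:mock.intro}, for some lattice in $E_+$.
\end{prop}

\begin{proof}
Decompose $E=(E_+\cap E_B^\perp)\oplus E_B\oplus(E_-\cap E_B^\perp)$. Splitting $Q$ into cosets of a
sublattice, we write $\Theta$ as a finite sum of products of three factors: a theta function with
rational characteristic, a mock theta function on $E_B$, and a monomial $e_\nu$.

The transform of the first factor is a finite sum of theta functions, and is periodic in $\tau$. The
transform of the third is $\tau^{-(s-r)/2}e^{-\pi i\ip{x-\nu}{x-\nu}/\tau}$. This tends to zero if
$r<s$, and equals $1$ if $r=s$. So we may assume that $E=E_B$ and that
$G=\prod_{\beta\in B}\vartheta(\beta(x),\tau)$. Then $\mu=(z_0,w_0)$ is rational, because $\mu_+$ is
rational and $\ip{\beta_j}{\mu}\in\Z$.

Directly from the definitions,
\[
\Theta|\sigma=\tau^{-r}\sum_{\nu\in\mu+Q}
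\frac{e^{-\pi i\ip{x-\nu}{x-\nu}/\tau}}{\prod_j\bigl(1-e^{-2\pi i\ip{\beta_j}{x-\nu}/\tau}\bigr)} .
\]
This function is $Q$-periodic in $z$. Fix $(w,\tau)$ and $\im z$ so that $c=\im(z-w)/\im\tau$
satisfies $p_j\cdot c\notin\Z$ for all $j$. Let $v$ lie in the dual lattice of $Q$ in $\R^r$. To find
the Fourier coefficient of $e^{2\pi iv\cdot z}$, unfold the sum and substitute
$z-z_0=w-w_0+\tau(t-v)$. The coefficient equals
\begin{equation}\label{eq:coefficient}
\frac{e^{-2\pi iv\cdot z_0}}{\operatorname{vol}(\R^r/Q)}\;e^{\pi i\tau v^2}
\int_{c+v+\tau^{-1}\R^r}
\frac{e^{-\pi i\tau t^2-2\pi i(w-w_0)\cdot t}}{\prod_j\bigl(1-e^{-2\pi ip_j\cdot(t-v)}\bigr)}\,dt .
\end{equation}
For $\re\tau>0$ we may rotate $\tau^{-1}\R^r$ to $\omega\R^r$. Indeed the intermediate contours avoid
the poles, and the integrand has Gaussian decay on them.

Now apply Lemma~\ref{lem:mordell}. As $v$ varies, all vertices lie in one rational lattice. So for
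sufficiently divisible $M$, every coefficient \eqref{eq:coefficient} converges along $\tau+Mn$, locally
uniformly in $(w,\tau)$. The limits are the coefficients of a series
\begin{equation}\label{eq:limit.series}
N=\sum_{v}\ \sum_{|\nu|\leq|c+v|}a_{v,\nu}\,e_{(v,\nu)} .
\end{equation}
The constants $a_{v,\nu}$ do not change while $c$ moves without any $p_j\cdot c$ becoming an integer.

We pass from coefficients to functions. As $\mu$ is rational, $\Theta$ is periodic under a sublattice
$Q_1\subset Q$, so $\Theta|\sigma$ is fixed by $T_\al$ for $\al\in Q_1$. For $M$ sufficiently
divisible, the same holds for all the functions $(\Theta|\sigma)(x,\tau+Mn)$. For fixed $(w,\tau)$,
their products with $G$ are thus holomorphic sections of one ample line bundle on
$\C^r/(Q_1+\tau Q_1)$. The spaces of such sections are finite dimensional, and have bases of theta
series which depend holomorphically on $(w,\tau)$. Locally in $(w,\tau)$, finitely many Fourier
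coefficients therefore serve as coordinates on them. This proves the asserted convergence.

The limit $N$ satisfies the heat equation and is fixed by $T_\al$, $\al\in Q_1$. By
\eqref{eq:limit.series} it is periodic in $\tau$ and under a lattice in $E$. The inequality
$|\nu|\leq|c+v|$ says that
\[
\tfrac12(v^2-\nu^2)+v\cdot c\geq-\tfrac12c^2 .
\]
The expansion of $G$ satisfies a bound of the same kind. So Lemma~\ref{lem:moderate}(b) applies to $GN$
with $a=(c,0)$, and $N$ is moderate. Proposition~\ref{prop:structure} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $L=L(\la)$. By Theorem~\ref{thm:1} and its proof, $R\chi_L$ is a finite combination of series
$\Theta_{\mu,B}$ with $\mu\in\la+\rho+\Gamma^*$. The $\mu_+$ are rational by \eqref{eq:finite.plus}. Take
$M$ as in Proposition~\ref{prop:limit} and divisible by $24$. Then $(\chi_L\cdot\sigma)(x,\tau+Mn)$
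converges locally uniformly on $X$ to a function $\chi'$, and $R\chi'$ is a finite combination of mock
theta functions.

By Proposition~\ref{prop:covariance}, each member of the sequence is the value at $\vac$ of a block of
$V$. By Lemma~\ref{lem:reduction}, so is $\chi'$. Now apply Proposition~\ref{prop:exhaustion}.
\end{proof}

\subsection{Completions}\label{sec:completion}

Let $Q$ be the even lattice chosen in the proof of Theorem~\ref{thm:1}. Let $\CM$ be the space of
meromorphic functions $N$ such that $GN$ is holomorphic, $\heat N=0$, and $W_{a,b}N=N$ for $a,b\in Q$.
This space contains all the $R\chi_L$, and it is stable under $SL_2(\Z)$.

From now on $B$ runs over the sets of exactly $s$ pairwise orthogonal isotropic positive roots. Then
$E_B^\perp\subset E_+$, and we write $x=(x^0,z,w)$, with $x^0\in(E_B^\perp)_\C$ and $(z,w)$ as in
\eqref{eq:coords}. Put
\[
\Lambda_B=\{a\in E_B\cap E_+\mid\ip{a}{B}\subset\Z\},\qquad
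\res_BN=\Bigl(N\prod_{\beta\in B}\ip{\beta}{x}\Bigr)\Big|_{z=w}.
\]
The \emph{top residues} of $N\in\CM$ are the functions $\res_B(W_{a,b}N)$, for all $B$ and
$a,b\in\Lambda_B$. They are the normalised $s$-fold residues of $N$ along the components of the loci
$\{\beta(x)\in\Z+\Z\tau\text{ for all }\beta\in B\}$. Let $\CM_0\subset\CM$ be the subspace on which all
of them vanish.

\begin{lemma}\label{lem:top}
The top residues of $N\in\CM$ are holomorphic functions of $(x^0,\tau)$ alone. The quotient
$\CM/\CM_0$ is finite dimensional. For sufficiently divisible $M$, the functions $N(x,\tau+M)$ and
$N(x,\tau)$ have the same top residues.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:leading}(b) to $W_{a,b}N$, successively for the roots in $B$. The only positive
roots in the span of $B$ are those of $B$, so at each step the pole is at most simple. After $s$ steps
the space is positive definite, and no polar divisors remain. So $\res_B(W_{a,b}N)$ is a holomorphic
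solution of the heat equation of $E_B^\perp$.

This solution is fixed by $W_{a',b'}$ for $a',b'$ in $Q^0=Q\cap E_B^\perp$. It is therefore a linear
combination of the finitely many theta series $\sum_{\nu\in\mu+Q^0}e_\nu$, with $\mu$ in the dual of
$Q^0$. Moreover $W_{a,b}N$ depends only on the classes of $a$ and $b$ modulo the finite index
sublattice $\{\al\in Q\cap\Lambda_B\mid\ip{\al}{\Lambda_B}\subset\Z\}$ of $\Lambda_B$. Hence $\CM/\CM_0$
is finite dimensional.

For $N_M(x,\tau)=N(x,\tau+M)$ we have
\[
(W_{a,b}N_M)(x,\tau)=e^{\pi iM\ip{a}{a}}(W_{a,b-Ma}N)(x,\tau+M).
\]
The theta series above are periodic in $\tau$, so the last assertion follows.
\end{proof}

Define
\[
g_B=\exp\Bigl(-\frac{\pi\,(z-w)\cdot(z+w-2\overline w)}{2\im\tau}\Bigr),\qquad
\Pi_BN=\frac{(\res_BN)(x^0,\tau)\;g_B}{\prod_{\beta\in B}\ip{\beta}{x}} .
\]

\begin{defn}
The \emph{completion} of $N\in\CM$ is
\begin{equation}\label{eq:completion}
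\widehat N=\sum_B\ \sum_{a,b\in\Lambda_B}W_{a,b}^{-1}\,\Pi_B\,W_{a,b}N .
\end{equation}
If $R\chi\in\CM$ we put $\widehat\chi=\widehat{R\chi}/R$.
\end{defn}

\begin{prop}\label{prop:completion}
The series \eqref{eq:completion} converges, $G\widehat N$ is real analytic, and $\widehat N$ has the
same top residues as $N$. The map $N\mapsto\widehat N$ has kernel $\CM_0$, and
$\widehat{N|\gamma}=\widehat N|\gamma$ for all $\gamma\in SL_2(\Z)$.
\end{prop}

\begin{proof}
Put $\|f\|=|f|e^{-\pi(\im z)^2/\im\tau}$. For $a,b\in\Lambda_B$, the function $\|W_{a,b}f\|$ is the
translate of $\|f\|$ by $b+\tau a$ in the variable $z$. Locally uniformly in $(w,\tau)$ we have
\[
\|g_B\|\leq C\exp\bigl(-\pi\, z\cdot\overline z/(2\im\tau)+C(z\cdot\overline z)^{1/2}\bigr).
\]
Only finitely many different residues occur in \eqref{eq:completion}. So, after multiplication by $G$,
its terms have Gaussian decay in $(a,b)$, locally uniformly. This remains true when $\overline w$ and
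$\overline\tau$ are replaced by independent variables close to them, which gives real analyticity.

We have $g_B=1$ on $z=w$. The term indexed by $(B,a,b)$ is the only one that is singular along all $s$
divisors through the corresponding component. Hence $\widehat N$ and $N$ have the same top residues,
and the kernel is $\CM_0$.

For equivariance write
\[
g_B=\exp\Bigl(-\frac{\pi(z^2-w^2)}{2\im\tau}\Bigr)
\exp\Bigl(\frac{\pi(z-w)\cdot\overline w}{\im\tau}\Bigr),
\]
and substitute $(x/(c\tau+d),\gamma\tau)$ for $(x,\tau)$. The second factor does not change. The first
is multiplied by $e^{\pi ic(z^2-w^2)/(c\tau+d)}$, since
$c\overline\tau+d=c\tau+d-2ic\im\tau$. The function $1/\prod\ip{\beta}{x}$ is multiplied by
$(c\tau+d)^s$. It follows that $\Pi_B$ commutes with $|\gamma$. Conjugation by $\gamma$ permutes the
$W_{a,b}$, $a,b\in\Lambda_B$, up to scalars, and the scalars cancel in \eqref{eq:completion}.
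\end{proof}

\begin{rem}
The following comparison with \cite{Zw} explains the name, and is not used in the proofs. With
$t=\im\tau$,
\[
g_B=(2t)^{s/2}\int_{\R^s}e^{-2\pi t(u+\im w/t)^2}e^{2\pi iu\cdot(z-w)}\,du .
\]
If $g_B$ is replaced by $e^{2\pi iu\cdot(z-w)}$, the sum over $b$ in \eqref{eq:completion} is evaluated
by the classical formula
\[
\sum_{m\in\Z}\frac{e^{2\pi iu(y-m)}}{y-m}=\frac{2\pi i\,e^{2\pi i\lfloor u\rfloor y}}{1-e^{-2\pi iy}},
\qquad u\notin\Z .
\]
One obtains a finite sum of mock theta functions with the top residues of $N$, which is a step function
of $u$. The Gaussian average over $u$ turns the steps into error functions.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $\mathcal X$ be the span of the classes of the $R\chi_L$ in $\CM/\CM_0$. It is finite dimensional by
Lemma~\ref{lem:top}. By Proposition~\ref{prop:completion} it suffices to show that $\mathcal X$ is
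nonzero, and stable under $\tau\mapsto\tau+1$ and under $\sigma$.

Each $R\chi_L$ is an eigenfunction of $\tau\mapsto\tau+1$. Let $N=R\,(\chi_L\cdot\sigma)\in\CM$, and let
$\chi'$ be the limit in Theorem~\ref{thm:2}. By Proposition~\ref{prop:limit}, $G(x,\tau)N(x,\tau+Mn)$
converges to $GR\chi'$ locally uniformly on all of $\h\times\CH$. So the top residues converge too. By
Lemma~\ref{lem:top} they do not depend on $n$. Hence $N\equiv R\chi'$ modulo $\CM_0$, and the class of
$N$ lies in $\mathcal X$.

The simple quotient $L(0)$ of $V$ is a $V$-module. Its supercharacter is holomorphic near $x=0$ and
equals $q^{-c/24}(1+O(q))$, so it does not vanish identically on $z=w$. Also $\res_BR\neq0$, because no
positive root outside $B$ vanishes on $z=w$. So $\res_B(R\chi_{L(0)})\neq0$.
\end{proof}

\section{The example of $\sll(m|n)$}\label{sec:example}

Let $\g=\sll(m|n)$ with $p=m-n>0$, equipped with the supertrace form and the distinguished Borel
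subalgebra. Then $\g^\#=\sll_m$, $h^\vee=p$ and $s=n$. Let $k$ be a positive integer, and let $V$ be the
quotient of $V^k(\g)$ by the ideal generated by the maximal ideal of $V^k(\sll_m)$. The irreducible
highest weight $V$-modules are the $L(\la)$ which are integrable over $\widehat\sll_m$.

\begin{prop}
The representation of Theorem~\ref{thm:3} is isomorphic to the representation of $SL_2(\Z)$ on the
integrable level $k$ characters of $\widehat\sll_p$. Its dimension is $\binom{k+p-1}{k}$.
\end{prop}

\begin{proof}
Take $B=\{\varepsilon_{p+j}-\delta_j\mid1\leq j\leq n\}$. Then $E_B^\perp$ is the real Cartan subalgebra
of $\sll_p$. Cancelling factors in \eqref{eq:R} shows that $\res_BR$ is a nonzero multiple of the
Weyl--Kac denominator of $\sll_p$. For $\chi$ in the span of the supercharacters put
$\chi^!=\res_B(R\chi)/\res_BR$.

By integrability, $\chi$ is symmetric under $S_m$, and transforms as a theta function of level $k$ under
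the root lattice of $\sll_m$. Since $m>n$, these symmetries permute transitively the components along
which top residues are taken. So $\widehat\chi=0$ if and only if $\chi^!=0$. The resulting injective map
$\widehat\chi\mapsto\chi^!$ commutes with $SL_2(\Z)$.

The function $\res_B(R\chi)$ is a holomorphic solution of the heat equation, and an $S_p$-anti-invariant
theta function of level $k+p$. Such functions are spanned by the Weyl--Kac numerators
\cite[Chapter 13]{K}. So $\chi^!$ is a combination of integrable level $k$ characters of
$\widehat\sll_p$.

These characters are indexed by partitions $\nu$ with fewer than $p$ rows and $\nu_1\leq k$. Given
$\nu$, let $\la=\sum\nu_i\varepsilon_i$. The level one modules with highest weights
$\varepsilon_1+\dots+\varepsilon_j$, $0\leq j\leq m$, are integrable \cite{KW01}. The module $L(\la)$ is
a subquotient of a tensor product of $k$ of them, so it is a $V$-module. Its lowest $L_0$-eigenspace is
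finite dimensional, with supercharacter the hook Schur polynomial of $\nu$ \cite{BR}. On $E_B^\perp$ this
restricts to the Schur polynomial of $\nu$. Hence $\chi^!_{L(\la)}$ is the character indexed by $\nu$
plus a combination of characters of larger conformal weight. By triangularity the map is surjective.
\end{proof}

Kac and Wakimoto \cite{KW3} obtained this representation from their modified supercharacters of tame
modules. The proposition shows that it is also the representation carried by all integrable modules
together.

\appendix

\section{Verification of modular covariance}\label{app}

We prove Proposition~\ref{prop:covariance}. The identities \eqref{eq:ward} do not change under
$\tau\mapsto\tau\pm1$, so it suffices to treat $\sigma$. Put
\[
A=e^{-2\pi ix_{[1]}}\tau^{-L_{[0]}},\qquad
\Phi'(u,x,\tau)=e^{-\pi ik(x,x)/\tau}\,\Phi(Au,\,x/\tau,\,-1/\tau).
\]
The operator $A$ is defined on $V$, because $x_{[1]}$ lowers degree, and it fixes $\vac$. From
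\[
\tau^{-L_{[0]}}a_{[n]}\tau^{L_{[0]}}=\tau^na_{[n]},\qquad
[x_{[1]},a_{[n]}]=[x,a]_{[n+1]}+k(x,a)\delta_{n,-1},
\]
we obtain, for $f\in\g(\!(t)\!)$,
\begin{equation}\label{eq:conjugation}
AfA^{-1}=f'-\frac{2\pi ik}{\tau}\res_{t=0}(x,f(t)),\qquad
f'(t)=e^{-2\pi it\ad x}f(\tau t).
\end{equation}

Let $f\in\g_{x,\tau}$. Then $(x,f(t))$ is an elliptic function with at most one pole modulo periods, so
its residue is zero. Also $f'(t+1)=f'(t)$ and $f'(t-1/\tau)=e^{2\pi i\ad x/\tau}f'(t)$. So
$f'\in\g_{x/\tau,-1/\tau}$, and $\Phi'(f\cdot u)=0$.

For $f=h\zeta$, equations \eqref{eq:conjugation} and \eqref{eq:zeta} give
\[
A\,(h\zeta(t,\tau))\,A^{-1}=\frac1\tau\,h\zeta(t,-1/\tau)-2\pi i\,h_{[1]}-\frac{2\pi ik(x,h)}{\tau}.
\]
These three terms are the three contributions to $\partial_h\Phi'(u)$. They come respectively from the
argument $x/\tau$, from $A$, and from the exponential factor. Hence
$\partial_h\Phi'(u)=\Phi'((h\zeta)\cdot u)$. \qed

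\end{document}
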